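\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=violet,citecolor=violet]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Notations}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\zb}{\bar\zeta}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Ricci-flat ALE 4-orbifolds with generic holonomy}
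\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the following.
\begin{itemize}
\item The Bando--Kasue--Nakajima conjecture becomes false when isolated orbifold points are allowed. For all $b^+,b^-\geq1$ there are infinitely many simply connected Ricci-flat ALE 4-orbifolds with holonomy $SO(4)$ and intersection form of signature $(b^+,b^-)$.
\item The examples with $b^+=1$ are Hermitian and non-K\"ahler. Those with $b^+,b^-\geq2$ are not even locally conformally K\"ahler, for either orientation.
\end{itemize}
The metrics are given by a closed formula. The conjecture for smooth manifolds remains open.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the following question.

\begin{question}\label{q:main}
Must a Ricci-flat ALE 4-orbifold with isolated singularities be self-dual or anti-self-dual?
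\end{question}

For manifolds, a positive answer was conjectured by Gibbons \cite{Gi} and by Bando--Kasue--Nakajima \cite{BKN,Na}. Orbifolds are the natural setting for the question, because the blow-up limits of non-collapsed Einstein 4-manifolds are in general Ricci-flat ALE orbifolds \cite{Ba}. Biquard--Hein \cite{BH} and Ozuch \cite{Oz} work in this class, and both point out that all of its known members have special holonomy. We show that the answer to Question \ref{q:main} is no.

\begin{definition}\label{def:ALE}
A \emph{Ricci-flat ALE orbifold} is a complete, connected, oriented Ricci-flat Riemannian 4-orbifold $(X,h)$ with finitely many singular points and with the following asymptotics. The complement of a compact set is identified with the complement of a ball in $\R^4/\Gamma$, where $\Gamma\subset SO(4)$ is finite and acts freely on $S^3$, and for some $\nu>0$ and all $k\geq0$,
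$$|\nabla^k(h-h_E)|=O(r^{-\nu-k}).$$
Here $h_E$ is the Euclidean metric and $r$ is the radius. We call $X$ \emph{simply connected} if its regular part is.
\end{definition}

We use the terminology of Li \cite{Li}, which rests on a theorem of Derdzi\'nski \cite{De}. An oriented Ricci-flat 4-dimensional metric is of
\begin{itemize}
\item Type I if $W^+\equiv0$;
\item Type II if $W^+$ has exactly two distinct eigenvalues at every point;
\item Type III if $W^+$ has three distinct eigenvalues on a dense open set.
\end{itemize}
Type II metrics are locally Hermitian and conformally K\"ahler, but not K\"ahler. The Type I ALE manifolds are Kronheimer's spaces and their quotients \cite{Kr,Su,Wr}. Li proved that the reversed Eguchi--Hanson metric is the only Hermitian non-K\"ahler ALE manifold with $\Gamma\subset SU(2)$. He conjectured the same for every $\Gamma$, and asked whether Type III occurs at all. Our main theorem shows that for orbifolds both types are abundant.

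\begin{theorem}\label{thm:main}
For all integers $b^+,b^-\geq1$ there are infinitely many pairwise non-diffeomorphic, simply connected Ricci-flat ALE orbifolds $(X,h)$ such that:
\begin{itemize}
\item the holonomy group of $h$ is $SO(4)$;
\item the intersection form of $X$ has signature $(b^+,b^-)$;
\item $X$ has at most $b^++b^-+1$ singular points, all with cyclic local groups;
\item $h$ is of Type II if $b^+=1$ and of Type III if $b^+\geq2$. The same holds for the opposite orientation, with $b^-$ in place of $b^+$.
\end{itemize}
\end{theorem}

The metrics are explicit. Fix integers $n\geq2$ and $0\leq d\leq n-1$, real numbers $z_1<\dots<z_n$, and weights $a=(a_1,\dots,a_n)\in(0,\infty)^n$. For $c\in\C^n$ put
\begin{equation}\label{eq:D}
D_k(c)=\sum_{|S|=k}\Delta_S^2\prod_{i\in S}c_i,\qquad
\Delta_S=\prod_{i<l,\ i,l\in S}(z_l-z_i),
\end{equation}
where $S$ runs over subsets of $\{1,\dots,n\}$ and $D_0=1$. This is the $k\times k$ Hankel determinant of the moments of $\sum c_i\delta_{z_i}$. On the half-plane $\{\zeta=z+i\rho:\rho>0\}$ define
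$$R_i=|\zeta-z_i|,\qquad w_i=a_i\frac{\zeta-z_i}{R_i},$$
$$A=D_d(w),\qquad B=D_{d+1}(w),\qquad E=D_d(aR)\,D_{d+1}(a/R)>0,$$
where products and quotients of vectors are taken componentwise. The metric is
\begin{equation}\label{eq:h}
h=E\,(d\rho^2+dz^2)+\frac1E\,\bigl|A\,d\phi_1+B\,d\phi_2\bigr|^2,
\end{equation}
oriented by $d\rho\wedge dz\wedge d\phi_1\wedge d\phi_2$.

The points $z_i$ cut the axis $\rho=0$ into open intervals $I_0,\dots,I_n$, numbered from left to right. On $I_j$ we have $w_i=a_i$ for $i\leq j$ and $w_i=-a_i$ for $i>j$. So $A$ and $B$ take constant real values $A_j$ and $B_j$ there, and we set
$$v_j=B_j\,\partial_{\phi_1}-A_j\,\partial_{\phi_2}.$$

\begin{definition}
The weights $a$ are \emph{admissible} if $v_0,\dots,v_n$ generate a lattice $\Lambda\subset\R^2$ in which every $v_j$ is primitive.
\end{definition}

\begin{theorem}\label{thm:explicit}
\leavevmode
\begin{enumerate}
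\item The metric \eqref{eq:h} is Ricci-flat. It is of Type I if $d=0$, Type II if $d=1$, and Type III if $d\geq2$. For the opposite orientation, replace $d$ by $n-1-d$.
\item If $a$ is admissible and $(\phi_1,\phi_2)\in\R^2/2\pi\Lambda$, then the completion of $h$ is a simply connected Ricci-flat ALE orbifold. It has at most $n$ singular points, all cyclic, and its intersection form has signature $(d,n-1-d)$.
\item If $1\leq d\leq n-2$ and the $z_i$ are rational, then the admissible weights are dense in $(0,\infty)^n$.
\end{enumerate}
\end{theorem}

The proof has the following steps.
\begin{itemize}
\item The ratio $B/A$ is the squared norm of an orthogonal polynomial for the complex weights $w$. The Einstein equations follow from the variation formulas for this polynomial and from one residue identity (Section \ref{sec:ricci}).
\item One local computation treats both the points $z_j$ and the point at infinity. It shows that $v_j$ is the Killing field which closes up smoothly, with period $2\pi$, along $I_j$ (Section \ref{sec:completion}).
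\item Along $I_n$, an eigenvalue of $W^+$ is a rational function of $z$ with exactly $d$ poles. A Type II metric allows only one pole (Section \ref{sec:weyl}).
\item The remaining difficulty is to remove the cone angles. For a prescribed torus action this is an overdetermined problem, with $n-1$ cone angles and only $n-2$ ratios of the lengths $|I_j|$. We therefore do not prescribe the action. The vectors $v_j$ are polynomial in $(z_i,a_i)$, so rational parameters produce a lattice. A congruence argument then makes all the $v_j$ primitive at once (Section \ref{sec:arith}).
\end{itemize}

In \cite{Li}, Hermitian non-K\"ahler ALE manifolds are identified with Bach-flat K\"ahler orbifolds that have a single orbifold point, at which the scalar curvature vanishes. With more orbifold points, such spaces exist in quantity.

\begin{corollary}\label{cor:bach}
For every $b\geq2$ there are infinitely many compact Bach-flat K\"ahler orbifold surfaces with isolated singularities and $b_2=b$, whose scalar curvature vanishes at one orbifold point and is positive elsewhere.
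\end{corollary}

We now discuss earlier work. We do not claim that \eqref{eq:h} is new as a local solution. Determinantal solutions of the reduced Einstein equations, and of the related self-duality equations, go back to \cite{BZ,KN,CFYG}. The case $d=0$ is the Gibbons--Hawking metric \cite{GH}. The case $d=1$ belongs to the Hermitian toric class studied by Biquard--Gauduchon \cite{BG} and Araneda--Lucietti \cite{AL}, and for $n=3$ to the Pleba\'nski--Demia\'nski class \cite{PD}. Toric instantons with cone singularities along invariant surfaces were constructed by harmonic maps in \cite{LS,KL}. Rational data on the axis and their degrees are used in \cite{DMT,ADN2}. The idea of meeting regularity conditions at rational points of an explicit family is familiar from Sasaki--Einstein geometry \cite{GMSW}. To our knowledge, Theorem \ref{thm:main} gives the first Ricci-flat ALE orbifolds with only isolated singularities that are not half-flat.

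On smooth manifolds the known results all point the other way. Nakajima \cite{Na} proved the conjecture for spin manifolds with $\Gamma\subset SU(2)$. Araneda--Lucietti \cite{AL} proved it for toric Hermitian metrics. Andersson--Dahl--Nilsson \cite{ADN1} proved it for toric metrics when $\Gamma\subset SU(2)$ or $|\Gamma|\in\{1,2,3,4,6\}$.

We do not settle the smooth conjecture, and we do not claim that our orbifolds arise as limits of smooth Einstein manifolds. What Theorem \ref{thm:main} shows is that no argument which also applies to orbifolds can prove the conjecture, even in the toric or the Hermitian case. For the metrics \eqref{eq:h}, smoothness is a Diophantine question.

\begin{question}
Are there admissible weights with $1\leq d\leq n-2$ for which every pair $v_{j-1},v_j$ is a basis of $\Lambda$?
\end{question}

\begin{convention}
\leavevmode
\begin{itemize}
\item $\partial=\partial/\partial\zeta$ and $\db=\partial/\partial\zb$.
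\item For $c\in\C^n$ and a function $f(x)$, we write $fc$ for the vector $(f(z_i)c_i)_i$, and $\int f\,dc=\sum_ic_if(z_i)$.
\item $\theta=A\,d\phi_1+B\,d\phi_2$ and $\theta_j=A_j\,d\phi_1+B_j\,d\phi_2$.
\item For a real form $\vartheta=\alpha\,d\phi_1+\beta\,d\phi_2$ we put $v(\vartheta)=\beta\,\partial_{\phi_1}-\alpha\,\partial_{\phi_2}$. Thus $v_j=v(\theta_j)$.
\end{itemize}
\end{convention}

\section{Preliminary results}

We first state the result of Derdzi\'nski that we need; see \cite[Proposition 5]{De} and \cite[Section 2]{Li}. It does not require completeness.

\begin{proposition}[Derdzi\'nski]\label{prop:de}
A connected oriented Ricci-flat 4-manifold $(Y,h)$ is of Type I, II or III. If on some open set $h$ is conformal to a K\"ahler metric inducing the given orientation, then it is of Type I or II.

In Type II, put $\lambda=|W^+|_h>0$. The simple eigenspace of $W^+$ is then locally spanned by the fundamental form of a complex structure $J$. The metric $\lambda^{2/3}h$ is K\"ahler for $J$, and $J\nabla_h\lambda^{-1/3}$ is a Killing field of $h$.
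\end{proposition}

Next we recall the Weyl--Papapetrou reduction; see for instance \cite{Ha}.

\begin{lemma}\label{lem:WP}
Let $t$ and $E$ be functions of $\zeta$ with $\Im t>0$ and $E>0$. The metric $E|d\zeta|^2+\frac{\rho}{\Im t}|d\phi_1+t\,d\phi_2|^2$ is Ricci-flat if
\begin{align}
\partial\db t&=\frac{\partial t-\db t}{2(\zeta-\zb)}+\frac{2\,\partial t\,\db t}{t-\bar t},\label{eq:ernst}\\
\partial\log E&=-\frac1{2(\zeta-\zb)}-2(\zeta-\zb)\frac{\partial t\,\partial\bar t}{(t-\bar t)^2}.\label{eq:conf}
\end{align}
\end{lemma}

\begin{proof}
Let $G$ be the matrix of the fibre metric, so that $\det G=\rho^2$. The mixed components of the Ricci tensor vanish. The fibre components vanish when $\operatorname{div}(\rho\,G^{-1}\nabla G)=0$, which is \eqref{eq:ernst}. On the base,
$$\mathrm{Ric}(\partial,\partial)=-\partial^2\log\rho+\partial\log E\;\partial\log\rho-\tfrac14\operatorname{tr}(G^{-1}\partial G)^2,$$
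where $\operatorname{tr}(G^{-1}\partial G)^2=2(\partial\log\rho)^2+2\,\partial t\,\partial\bar t/(\Im t)^2$. This vanishes by \eqref{eq:conf}. Hence $\mathrm{Ric}=\psi E|d\zeta|^2$ for a function $\psi$. The contracted Bianchi identity reads $\psi\,d\log\rho=0$, so $\psi=0$.
\end{proof}

Finally we recall Heine's formulas for orthogonal polynomials \cite{Sz}. We include the proof because our weights are complex. For $c\in\C^n$ put
$$U_c(y)=D_d\bigl((y-x)c\bigr),\qquad V_c(y)=D_{d+1}\Bigl(\frac c{y-x}\Bigr).$$
By \eqref{eq:D}, $U_c$ is a polynomial and $V_c$ is a rational function, and as $y\to\infty$,
\begin{equation}\label{eq:lead}
U_c=D_d(c)\,y^d+O(y^{d-1}),\qquad V_c=D_{d+1}(c)\,y^{-d-1}+O(y^{-d-2}).
\end{equation}

\begin{lemma}\label{lem:heine}
We have $V_c(y)=\int\frac{U_c(x)}{y-x}\,dc$. Suppose $D_d(c)\neq0$, and put $p=U_c/D_d(c)$, $C=V_c/D_d(c)$ and $t=D_{d+1}(c)/D_d(c)$. Then $p$ is monic of degree $d$, $t=\int p^2\,dc$, and
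\begin{equation}\label{eq:orth}
\int pf\,dc=0\quad(\deg f<d),\qquad \int\frac{pf}{y-x}\,dc=f(y)C(y)\quad(\deg f\leq d).
\end{equation}
If $c$ varies with derivative $\dot c$, then $\deg\dot p<d$ and
\begin{equation}\label{eq:var}
\dot t=\int p^2\,d\dot c,\qquad \int\dot pf\,dc=-\int pf\,d\dot c\quad(\deg f<d).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:D}, $V_c$ has at most a simple pole at $z_i$, with residue $c_iU_c(z_i)$. It vanishes at infinity, which gives the first formula. Expand this formula in powers of $1/y$ and compare with \eqref{eq:lead}. We get the orthogonality relations and $\int px^d\,dc=t$. The second part of \eqref{eq:orth} follows because $(f(x)-f(y))/(x-y)$ has degree less than $d$ in $x$. Differentiating these identities gives \eqref{eq:var}.
\end{proof}

\section{The Ricci-flat equation}\label{sec:ricci}

The conformal factor $E$ is controlled by the following identity.

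\begin{lemma}\label{lem:key}
We have $E=U_{\bar w}(\zeta)V_w(\zeta)$, and
\begin{equation}\label{eq:key}
\Im(\bar AB)=\rho E,\qquad 2(\zeta-\zb)\,\partial E=U_w(\zeta)V_{\bar w}(\zeta)-E.
\end{equation}
\end{lemma}

\begin{proof}
Since $(\zeta-x)\bar w=aR$ and $w/(\zeta-x)=a/R$, we have $U_{\bar w}(\zeta)=D_d(aR)$ and $V_w(\zeta)=D_{d+1}(a/R)$. Consider the rational function
$$\Psi(y)=(y-\zeta)\,U_w(y)V_{\bar w}(y)-(y-\zb)\,U_{\bar w}(y)V_w(y).$$
By Lemma \ref{lem:heine}, its residue at $z_i$ is
$$\bigl[(z_i-\zeta)\bar w_i-(z_i-\zb)w_i\bigr]U_w(z_i)U_{\bar w}(z_i)=0.$$
By \eqref{eq:lead}, it tends to $A\bar B-\bar AB$ at infinity. So $\Psi$ is constant. Evaluating at $y=\zeta$ gives $\bar AB-A\bar B=(\zeta-\zb)E$, which is the first identity.

The equation $\Psi'(\zeta)=0$ reads
$$U_w(\zeta)V_{\bar w}(\zeta)-E=(\zeta-\zb)\,(U_{\bar w}V_w)'(\zeta).$$
At $y=\zeta$, the $y$-derivatives of $(y-z_i)\bar w_i$ and $w_i/(y-z_i)$ are $2\partial(a_iR_i)$ and $2\partial(a_i/R_i)$. Hence $(U_{\bar w}V_w)'(\zeta)=2\,\partial E$.
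\end{proof}

In particular $A\neq0$ for $\rho>0$, and $t=B/A$ has $\Im t=\rho E/|A|^2>0$. So \eqref{eq:h} is a Riemannian metric of the form considered in Lemma \ref{lem:WP}.

Let $p,C$ be the functions of Lemma \ref{lem:heine} for the weights $w$, and let $\hat p,\hat C$ be those for $\bar w$. By Lemma \ref{lem:key},
\begin{equation}\label{eq:tt}
E=|A|^2\,\hat p(\zeta)C(\zeta),\qquad t-\bar t=(\zeta-\zb)\,\hat p(\zeta)C(\zeta).
\end{equation}
The weights satisfy
$$\partial w=\frac{w}{2(\zeta-x)},\qquad\db w=-\frac{w}{2(\zb-x)},\qquad\partial\bar w=-\frac{\bar w}{2(\zeta-x)}.$$
Therefore \eqref{eq:var} and \eqref{eq:orth} give
\begin{equation}\label{eq:dt}
\partial t=\tfrac12\,p(\zeta)C(\zeta),\qquad\db t=-\tfrac12\,p(\zb)C(\zb),\qquad\partial\bar t=-\tfrac12\,\hat p(\zeta)\hat C(\zeta).
\end{equation}

\begin{proposition}\label{prop:ricci}
The metric $h$ is Ricci-flat.
\end{proposition}

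\begin{proof}
By \eqref{eq:key}, \eqref{eq:tt} and \eqref{eq:dt},
$$2(\zeta-\zb)\,\partial\log E+1=\frac{p(\zeta)\hat C(\zeta)}{\hat p(\zeta)C(\zeta)}=-4(\zeta-\zb)^2\frac{\partial t\,\partial\bar t}{(t-\bar t)^2}.$$
This is \eqref{eq:conf}.

For \eqref{eq:ernst}, let $p_1$ be the polynomial obtained by applying $\db$ to the coefficients of $p$. It has degree less than $d$. Apply $\db$ to $\partial t=\frac12\int\frac{p^2}{\zeta-x}\,dw$. Partial fractions and \eqref{eq:orth} give
\begin{equation}\label{eq:mixed}
\partial\db t=-\frac14\int\frac{p^2\,dw}{(\zeta-x)(\zb-x)}+\int\frac{p\,p_1}{\zeta-x}\,dw
=\frac{\partial t+\db t}{2(\zeta-\zb)}+p_1(\zeta)C(\zeta).
\end{equation}
To compute $p_1(\zeta)$ we introduce
$$q(x)=\frac{p(\zeta)(\zb-x)\hat p(x)+(\zeta-\zb)\hat p(\zeta)p(x)}{\zeta-x}-p(\zeta)p(x).$$
The numerator vanishes at $x=\zeta$ and the terms of degree $d$ cancel. So $q$ is a polynomial of degree less than $d$. Since $(\zb-x)w/(\zeta-x)=\bar w$, equations \eqref{eq:orth} and \eqref{eq:tt} show that
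$$\int qf\,dw=(t-\bar t)f(\zeta)\qquad(\deg f<d).$$
Take $f=p_1$ and use \eqref{eq:var}. We have $q(\zb)=(\hat p(\zeta)-p(\zeta))\,p(\zb)$, so
$$(t-\bar t)\,p_1(\zeta)=\frac12\int\frac{pq}{\zb-x}\,dw=\tfrac12\,q(\zb)C(\zb)=\bigl(p(\zeta)-\hat p(\zeta)\bigr)\db t.$$
Multiplying by $C(\zeta)/(t-\bar t)$ gives
$$p_1(\zeta)C(\zeta)=\frac{2\,\partial t\,\db t}{t-\bar t}-\frac{\db t}{\zeta-\zb}.$$
Substituting this into \eqref{eq:mixed} yields \eqref{eq:ernst}.
\end{proof}

\section{The metric completion}\label{sec:completion}

\subsection{A local model}

Let $(r_1,r_2)$ be coordinates on the closed quadrant, and put $|r|^2=r_1^2+r_2^2$. Call a function \emph{even} if it is a real smooth function of $(r_1^2,r_2^2)$. Call it \emph{regular} if it has the form $f+ir_1r_2f'$ with $f$ and $f'$ even. The regular functions form a ring. We use the same words for linear combinations of $d\phi_1$ and $d\phi_2$ with such coefficients.

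\begin{lemma}\label{lem:corner}
Let $\theta^\pm$ be regular forms on a relatively open neighbourhood $O$ of the origin in the quadrant. Suppose that $\theta^+=\theta'$ on $\{r_2=0\}$ and $\theta^-=\theta''$ on $\{r_1=0\}$, for constant real forms $\theta',\theta''$. Put $\Theta=r_1\theta^+-ir_2\theta^-$. Then there is an even function $\tilde E$ with
$$\Re\Theta\wedge\Im\Theta=r_1r_2\tilde E\,d\phi_1\wedge d\phi_2,\qquad\theta''\wedge\theta'=\tilde E(0)\,d\phi_1\wedge d\phi_2.$$
Suppose $\tilde E>0$ on $O$. Let $\psi_1,\psi_2$ be the linear coordinates with $\partial_{\psi_1}=v(\theta'')$ and $\partial_{\psi_2}=v(\theta')$. Then
$$\tilde h=\tilde E\,(dr_1^2+dr_2^2)+\tilde E^{-1}|\Theta|^2$$
is a smooth metric in the coordinates $(r_1e^{i\psi_1},r_2e^{i\psi_2})\in\C^2$ over all of $O$, and $\tilde h=\tilde E(0)h_E+O(|r|^2)$.
\end{lemma}

\begin{proof}
Write $\theta^\pm=\theta_0^\pm+ir_1r_2\theta_1^\pm$ with even forms. Then $\Re\Theta=r_1\beta_1$ and $\Im\Theta=-r_2\beta_2$, where
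$$\beta_1=\theta_0^++r_2^2\theta_1^-,\qquad\beta_2=\theta_0^--r_1^2\theta_1^+.$$
So $\tilde E\,d\phi_1\wedge d\phi_2=\beta_2\wedge\beta_1$, which proves the first assertion.

Put $\delta=\tilde E(0)$. Then $\theta'=-\delta\,d\psi_1$, $\theta''=\delta\,d\psi_2$ and $d\phi_1\wedge d\phi_2=\delta\,d\psi_1\wedge d\psi_2$. Hence
$$\beta_1=-f_1\,d\psi_1+r_2^2k_1\,d\psi_2,\qquad\beta_2=r_1^2k_2\,d\psi_1+f_2\,d\psi_2,$$
with even coefficients. Here $f_1=\delta$ on $\{r_2=0\}$ and $f_2=\delta$ on $\{r_1=0\}$. It follows that $\delta\tilde E=f_1f_2+r_1^2r_2^2k_1k_2$, so $\tilde E=f_l$ on $\{r_l=0\}$ for $l=1,2$. Thus $f_l^2/\tilde E-\tilde E$ is $r_l^2$ times an even function.

Consequently $\tilde h-\tilde Eh_E$ is a quadratic form in $r_1^2d\psi_1$ and $r_2^2d\psi_2$ with even coefficients. These two 1-forms are smooth on $\C^2$ and vanish at the origin. At a point of $\{r_l=0\}$ the form $\tilde h$ is still positive definite: the form $r_l^2d\psi_l$ vanishes there, and the other angle $\psi_m$ has coefficient $r_m^2f_m^2/\tilde E$, where $f_m=\delta$.
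\end{proof}

\subsection{The axis and the end}

Let $O_j=\{\rho>0\}\cup I_{j-1}\cup\{z_j\}\cup I_j$. On $O_j$ write
$$\zeta-z_j=\tfrac12(r_1+ir_2)^2.$$
Then $\rho=r_1r_2$, $R_j=|r|^2/2$ and $w_j=a_j(r_1+ir_2)/(r_1-ir_2)$. The other $w_i$ are regular on $O_j$.

Let $\theta^\pm$ be obtained from $\theta$ by replacing $w_j$ with $\pm a_j$. These forms are regular, with $\theta^+=\theta_j$ on $I_j$ and $\theta^-=\theta_{j-1}$ on $I_{j-1}$. Since $\theta$ is affine in $w_j$,
$$(r_1-ir_2)\,\theta=r_1\theta^+-ir_2\theta^-=\Theta.$$
By \eqref{eq:key}, $\Re\theta\wedge\Im\theta=\rho E\,d\phi_1\wedge d\phi_2$. So $\tilde E=2R_jE$ and $h=\tilde h$. By \eqref{eq:D}, $\tilde E$ is positive on $O_j$, and its value at $z_j$ is
\begin{equation}\label{eq:delta}
\delta_j:=\det(v_{j-1},v_j)=2a_j\,D_d\bigl(|z_j-x|\,a\bigr)^2>0.
\end{equation}
Lemma \ref{lem:corner} now shows that $h$ is a smooth metric on the open subset $\tilde O_j\subset\C^2$ lying over $O_j$. The coordinate rotations of $\C^2$ are generated by $v_{j-1}$ and $v_j$, and the complex orientation agrees with ours. No condition on $a$ has been used so far.

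Near infinity write $1/\zeta=2(r_1-ir_2)^2$. Then
$$\rho=\frac{r_1r_2}{|r|^4},\qquad|d\zeta|^2=\frac{dr_1^2+dr_2^2}{|r|^6},\qquad\frac\zeta{|\zeta|}=\frac{r_1+ir_2}{r_1-ir_2}.$$
We have $w_i=\frac\zeta{|\zeta|}a_i\eta_i$, where $\eta_i=(1-z_i/\zeta)/|1-z_i/\zeta|$. For small $|r|$, the function $\eta_i$ is regular and equals $1$ on both axes. Put $\theta^\pm=D_d(a\eta)\,d\phi_1\pm D_{d+1}(a\eta)\,d\phi_2$. By homogeneity of $D_k$,
$$(r_1-ir_2)\Bigl(\frac\zeta{|\zeta|}\Bigr)^{-d}\theta=r_1\theta^+-ir_2\theta^-.$$
So Lemma \ref{lem:corner} applies with $\theta'=\theta_n$ and $\theta''=(-1)^d\theta_0$. This time $\tilde E=E/|r|^2$, and
\begin{equation}\label{eq:infty}
h=|r|^{-4}\,\tilde h,\qquad\delta_\infty:=|\det(v_0,v_n)|=\tilde E(0)=2D_d(a)D_{d+1}(a)>0.
\end{equation}
Since $\tilde h$ is smooth and $\tilde h=\delta_\infty h_E+O(|r|^2)$, inversion in a sphere gives coordinates in which $h$ satisfies the estimates of Definition \ref{def:ALE} with $\nu=2$.

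\subsection{The orbifold}

Assume now that $a$ is admissible, and let $T=\R^2/2\pi\Lambda$. Let $X$ be the quotient of $\{\rho\geq0\}\times T$ in which the circle generated by $v_j$ is collapsed over $I_j$, and the whole torus is collapsed over each $z_j$.

\begin{proposition}\label{prop:orbifold}
$(X,h)$ is a simply connected Ricci-flat ALE orbifold. It is smooth away from the $n$ points $z_j$. The local groups and the group at infinity are the cyclic groups
$$\Gamma_j=\Lambda/(\Z v_{j-1}+\Z v_j),\qquad\Gamma=\Lambda/(\Z v_0+\Z v_n).$$
Their orders are $\delta_j$ and $\delta_\infty$ divided by the covolume of $\Lambda$.
\end{proposition}

\begin{proof}
The part of $X$ over $O_j$ is $\tilde O_j/\Gamma_j$. Here $\alpha v_{j-1}+\beta v_j\in\Lambda$ acts by $(e^{2\pi i\alpha},e^{2\pi i\beta})$. If $\alpha\in\Z$, then $\beta v_j\in\Lambda$, so $\beta\in\Z$ because $v_j$ is primitive. The same holds with $\alpha$ and $\beta$ exchanged. Thus $\Gamma_j$ acts freely away from the origin. It is cyclic, being a quotient of $\Lambda/\Z v_j\cong\Z$. The same argument applies to $\Gamma$.

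The two charts containing $I_j$ are compatible. In each of them $(\rho e^{i\psi},z,\psi')$ are smooth local coordinates along $I_j$, where $\partial_\psi=v_j$ and $\psi'$ is a complementary linear coordinate. By \eqref{eq:infty}, $X$ is the union of a compact set and an ALE end, so it is complete.

The regular part of $X$ is obtained from $\{\rho>0\}\times T$ by adding surfaces with meridians $v_j$, and possibly some points. So its fundamental group is $\Lambda/\langle v_0,\dots,v_n\rangle$, which is trivial.
\end{proof}

\begin{proposition}\label{prop:signature}
The intersection form of $X$ has signature $(d,n-1-d)$.
\end{proposition}

\begin{proof}
Let $S_j$ be the surface over $\overline{I_j}$, co-oriented by $v_j$. The space $X$ retracts onto the chain of spheres $S_1,\dots,S_{n-1}$. Normalize $\det$ so that $\Lambda$ has covolume one, and put $m_j=|\Gamma_j|=\det(v_{j-1},v_j)$. The rational intersection matrix $Q$ is tridiagonal and is given by the usual toric relations (compare \cite{OR})
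$$S_{j-1}\cdot S_j=\frac1{m_j},\qquad\frac{v_{j-1}}{m_j}+(S_j\cdot S_j)\,v_j+\frac{v_{j+1}}{m_{j+1}}=0.$$
By induction, the $k$-th leading principal minor of $-Q$ is $\det(v_0,v_{k+1})/(m_1\cdots m_{k+1})$. In particular $Q$ is nondegenerate. By Sturm's rule, $b^+$ is the number of sign changes in the sequence $\det(v_0,v_1),\dots,\det(v_0,v_n)$.

To count these, consider the plane vectors $u_j=(A_j/A_n,B_j/B_n)$, which are defined for all positive weights. The determinants $\det(u_j,u_k)$ and $\det(v_j,v_k)$ have the same sign. By \eqref{eq:delta}, each $u_j$ is obtained from $u_{j-1}$ by turning through an angle in $(0,\pi)$. Since $u_0=(-1)^d(1,-1)$ and $u_n=(1,1)$, the sum of these angles is congruent to $\pi/2$ modulo $\pi$. By continuity it is independent of $a$.

Take $a_i=s^i$ and let $s\to0$. The term $S=\{1,\dots,k\}$ then dominates \eqref{eq:D}. So $u_j\to(-1)^{d-j}(1,-1)$ for $j\leq d$, and $u_j\to(1,1)$ for $j>d$. The sum of the angles is therefore $d\pi+\pi/2$, and there are $d$ sign changes.
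\end{proof}

\section{The Weyl curvature}\label{sec:weyl}

This section is local, and $a$ need not be admissible. We work on the smooth manifold $\tilde O_n$.

\subsection{Reversing the orientation}

\begin{lemma}\label{lem:dual}
Let $a_i^*=a_i^{-1}\prod_{l\neq i}(z_i-z_l)^{-2}$ and $d^*=n-1-d$. The metrics \eqref{eq:h} defined by $(a,d)$ and $(a^*,d^*)$ are locally homothetic, by a map that reverses the orientation.
\end{lemma}

\begin{proof}
Put $\Pi_i=\prod_{l\neq i}(z_i-z_l)$ and $\Delta=\Delta_{\{1,\dots,n\}}$. For complementary sets $S$ and $S'$ we have $\Delta_S=\Delta\,\Delta_{S'}/\prod_{i\in S'}|\Pi_i|$. Hence
$$D_k(c)=\Delta^2c_1\cdots c_n\;D_{n-k}\bigl(c^{-1}\Pi^{-2}\bigr).$$
Put $\kappa=\Delta^2a_1\cdots a_n$. We obtain $(A,B)=\kappa e^{i\chi}(\overline{B^*},\overline{A^*})$ for a real function $\chi$, and $E=\kappa^2E^*$. So $h=\kappa^2h^*$ under the substitution $(\phi_1^*,\phi_2^*)=(\phi_2,\phi_1)/\kappa$.
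\end{proof}

\subsection{The curvature along the axis}

Let $S\subset\tilde O_n$ be the surface over $I_n$. It lies in the fixed set of the circle generated by $v_n$, so it is totally geodesic. Let $\sigma$ be the self-dual form along $S$ given by the sum of the area forms of the tangent and normal planes. It is parallel along $S$. The circle acts on $\Lambda^+|_S$ by rotations about $\sigma$. So $W^+\sigma=\mu\sigma$ for a function $\mu(z)$, and the other two eigenvalues are $-\mu/2$.

Let $P$ be the monic orthogonal polynomial of degree $d$ for the positive weights $a$. It has $d$ simple zeros $x_1,\dots,x_d$, all in $[z_1,z_n]$.

\begin{proposition}\label{prop:mu}
There are constants $c_k>0$ such that, on $I_n$,
$$\mu=\pm\sum_{k=1}^d\frac{c_k}{(z-x_k)^3}.$$
\end{proposition}

\begin{proof}
Let $\xi=\partial_{\phi_1}$, and put $t=t_1+it_2$ and $u=|\xi|^2=|A|^2/E=\rho/t_2$. An oriented orthonormal coframe is
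$$e^1=E^{1/2}dz,\quad e^2=u^{1/2}(d\phi_1+t_1d\phi_2),\quad e^3=E^{1/2}d\rho,\quad e^4=u^{-1/2}\rho\,d\phi_2,$$
and $e^{12}+e^{34}$ tends to $\sigma$ along $S$. Let $F=d\xi^\flat=d\bigl(u(d\phi_1+t_1d\phi_2)\bigr)$. Using \eqref{eq:tt} and \eqref{eq:dt}, we compute
\begin{equation}\label{eq:F}
|A|\,(F_{12}+F_{34})=\partial_zu+\frac{u^2}\rho\,\partial_\rho t_1=-\frac{2u^2}\rho\Im\partial t=-\frac u\rho\Im\frac{p(\zeta)}{\hat p(\zeta)}.
\end{equation}

Now fix $z>z_n$ and let $\rho\to0$. Then $w=a+i\rho\,a/(z-x)+O(\rho^2)$, so
$$p=P+i\rho\dot P+O(\rho^2),\qquad\hat p=P-i\rho\dot P+O(\rho^2).$$
Let $C$ now denote the function of Lemma \ref{lem:heine} for the weights $a$. By \eqref{eq:var} and \eqref{eq:orth}, $\int\dot Pf\,da=-f(z)C(z)$ whenever $\deg f<d$. The polynomials $L_k=P/(x-x_k)$ form an orthogonal basis of the polynomials of degree less than $d$. Hence
$$\dot P(z)=-C(z)\sum_k\frac{L_k(z)^2}{\int L_k^2\,da}.$$
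On the axis, \eqref{eq:tt} gives $u=1/(P(z)C(z))$. So the limit of \eqref{eq:F} is
$$A_n\langle F,\sigma\rangle=-2u\,\frac{\dot P(z)}{P(z)}=\sum_k\frac2{(z-x_k)^2\int L_k^2\,da}.$$

Finally, a Killing field satisfies $\nabla_YF=\pm2\,\mathrm{Rm}(Y\wedge\xi)$, with a sign depending only on conventions. Since $h$ is Ricci-flat, $\mathrm{Rm}(\sigma)=\mu\sigma$. Along $S$ we have $|\partial_z|\,|\xi|=A_n$, so $\partial_z\langle F,\sigma\rangle=\pm2A_n\mu$. The proposition follows.
\end{proof}

\subsection{The three types}

\begin{proposition}\label{prop:types}
The metric $h$ is of Type I if $d=0$, Type II if $d=1$, and Type III if $d\geq2$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:mu}, $W^+\not\equiv0$ when $d\geq1$.

\emph{The case $d\geq2$.} Suppose $h$ is of Type II. Along $S$, the fundamental form of the complex structure $J$ of Proposition \ref{prop:de} is $\pm\sigma$, and $\lambda$ is a constant multiple of $|\mu|$. Since $\lambda$ is invariant under the torus, $\nabla\lambda$ is tangent to $S$. So along $S$,
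$$J\nabla\lambda^{-1/3}=\pm A_n^{-1}\,\partial_z(\lambda^{-1/3})\;\xi.$$
Both this field and $\xi$ are Killing fields of the surface $S$, and $\xi\neq0$. Hence $\partial_z(\lambda^{-1/3})$ is constant, and $\mu=(\alpha+\beta z)^{-3}$ for constants $\alpha,\beta$. This rational function has at most one pole, which contradicts Proposition \ref{prop:mu}. So $h$ is of Type III.

\emph{The case $d=1$.} Put $\tau=\sum a_iR_i$ and $\tau_1=\sum a_iz_iR_i$. Let $s_k=\sum w_iz_i^k$. Since $w_i=2\db(a_iR_i)$ and $(\zb-z_i)w_i=a_iR_i$, we have
$$s_0=2\db\tau,\qquad s_1=2\db\tau_1=\zb s_0-\tau,\qquad s_2=\zb s_1-\tau_1.$$
Therefore
$$A=2\db\tau,\qquad B=s_0s_2-s_1^2=2(\tau\db\tau_1-\tau_1\db\tau).$$
The form $\Phi=\Re(d\zeta\wedge\bar\theta)$ is the fundamental form of an orthogonal almost complex structure $J$ inducing our orientation. The form
$$\tau^{-2}\Phi=-d(1/\tau)\wedge d\phi_1+d(\tau_1/\tau)\wedge d\phi_2$$
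is closed. Moreover $J^*\theta=\pm E\,d\zeta$. Solving this equation by means of \eqref{eq:key} gives
$$J^*d\phi_2=\pm\frac{*d\tau}\rho,\qquad J^*d\phi_1=\mp\frac{\tau*d\tau_1-\tau_1*d\tau}\rho,$$
where $*$ is the Hodge star of the half-plane. Both forms are closed, because $d(\rho^{-1}*dR_i)=0$ for every $i$. So the forms of type $(1,0)$ have a closed basis, and $J$ is integrable. Thus $\tau^{-2}h$ is K\"ahler on $\{\rho>0\}$. Since $W^+\not\equiv0$, the metric $h$ is of Type II.

\emph{The case $d=0$.} Here $h$ is the Gibbons--Hawking metric with potential $\sum a_i/R_i$, so it is half-flat \cite{GH}. Lemma \ref{lem:dual} and Proposition \ref{prop:mu} show that $W^-\not\equiv0$. Hence $W^+\equiv0$.
\end{proof}

\section{Removing the cone angles}\label{sec:arith}

\subsection{Admissible weights}

If the $z_i$ and $a_i$ are rational, then the $v_j$ generate a lattice. This is not yet enough, since a non-primitive $v_j$ gives a cone angle along the whole surface over $I_j$. We must make $n+1$ vectors primitive at the same time.

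\begin{proposition}\label{prop:dense}
Let $1\leq d\leq n-2$ and $z_1,\dots,z_n\in\Q$. Every nonempty open set $\mathcal U\subset(0,\infty)^n$ contains admissible weights.
\end{proposition}

\begin{proof}
Let $\epsilon^j\in\{\pm1\}^n$ be the vector whose first $j$ entries are $+1$ and whose other entries are $-1$. Then $A_j=D_d(\epsilon^ja)$ and $B_j=D_{d+1}(\epsilon^ja)$.

\emph{Step 1. For $1\leq k\leq n-1$, the polynomial $D_k(c)$ is irreducible over $\C$.} It is homogeneous and has degree one in each variable. So in a nontrivial factorization, the factors would be homogeneous polynomials in complementary nonempty sets of variables $S_1$ and $S_2$. Every subset of size $k$ contributes a nonzero monomial to $D_k$, so all such subsets would meet $S_1$ in the same number of elements. This is false: take a subset containing some $i\in S_1$ and omitting some $l\in S_2$, and exchange $i$ for $l$.

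In particular, the common zero set of $D_d$ and $D_{d+1}$ has dimension at most $n-2$.

\emph{Step 2. Choice of a curve.} For $b\in(\C^*)^n$ put $b[s]=(b_1s,b_2s^2,\dots,b_ns^n)$. In $D_k(\epsilon^jb[s])$, the lowest power of $s$ comes only from $S=\{1,\dots,k\}$. The highest comes only from $S=\{n-k+1,\dots,n\}$. Hence
\begin{equation}\label{eq:H}
D_k(\epsilon^jb[s])=\Delta_{\{1,\dots,k\}}^2\,b_1\cdots b_k\;s^{k(k+1)/2}\,H_{k,j}(s),
\end{equation}
where $H_{k,j}$ is a polynomial of degree exactly $k(n-k)$, and $H_{k,j}(0)=\pm1$. The factor in front of $H_{k,j}$ does not depend on $j$.

The map $(b,s)\mapsto(\epsilon^jb[s],s)$ is an automorphism of $(\C^*)^{n+1}$. By Step 1, the set of $(b,s)\in(\C^*)^{n+1}$ with $H_{d,j}(s)=H_{d+1,j}(s)=0$ has dimension at most $n-1$. So its projection to the $b$-space is not Zariski dense. On the other hand $\mathcal U\cap\Q^n$ is Zariski dense. We can therefore fix $b\in\mathcal U\cap\Q^n$ such that $H_{d,j}$ and $H_{d+1,j}$ are coprime in $\Q[s]$ for every $j=0,\dots,n$.

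\emph{Step 3. Choice of a point on the curve.} There are polynomials $P_j,Q_j\in\Z[s]$ and nonzero integers $M_j$ with
\begin{equation}\label{eq:bezout}
P_jH_{d,j}+Q_jH_{d+1,j}=M_j.
\end{equation}
Choose a positive integer $M$ divisible by all the $M_j$, and by the numerators and denominators of all nonzero coefficients of the $H_{d,j}$ and $H_{d+1,j}$. Let $N$ be a positive multiple of $M^2$, and set
$$s=\frac N{N+1},\qquad a=b[s],\qquad N_{k,j}=(N+1)^{k(n-k)}H_{k,j}(s)\quad(k=d,d+1).$$
For large $N$ we have $a\in\mathcal U$. The constant term of $H_{k,j}$ contributes $\pm(N+1)^{k(n-k)}$ to $N_{k,j}$, and every other term contributes an integer multiple of $M$. So $N_{k,j}$ is an integer, congruent to $\pm1$ modulo $M$.

We claim that no prime $\ell$ divides both $N_{d,j}$ and $N_{d+1,j}$.
\begin{itemize}
\item If $\ell\mid M$, then $N_{d,j}\equiv\pm1$ modulo $\ell$.
\item If $\ell\nmid M$ and $\ell\mid N+1$, then $N_{d,j}$ is congruent to $N^{d(n-d)}$ times the leading coefficient of $H_{d,j}$. This is a unit modulo $\ell$.
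\item If $\ell\nmid M(N+1)$, then $s$ is $\ell$-integral and $M_j$ is a unit modulo $\ell$. The claim follows from \eqref{eq:bezout}.
\end{itemize}

By \eqref{eq:H}, $A_j=\alpha N_{d,j}$ and $B_j=\beta N_{d+1,j}$, with positive numbers $\alpha,\beta$ independent of $j$. So every $v_j$ is a primitive vector of the lattice $\Z\beta\,\partial_{\phi_1}+\Z\alpha\,\partial_{\phi_2}$. It remains primitive in the subgroup generated by $v_0,\dots,v_n$, which has rank two by \eqref{eq:delta}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Part (1) follows from Propositions \ref{prop:ricci} and \ref{prop:types} and Lemma \ref{lem:dual}. Part (2) follows from Propositions \ref{prop:orbifold} and \ref{prop:signature}. Part (3) is Proposition \ref{prop:dense}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $n=b^++b^-+1$, $d=b^+$ and rational $z_i$. Theorem \ref{thm:explicit} gives orbifolds with the stated singularities, signature and types.

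Neither $W^+$ nor $W^-$ vanishes identically. A 4-dimensional Ricci-flat metric that is locally symmetric or locally reducible is flat. One with restricted holonomy in $U(2)$ is half-flat. By Berger's classification, the holonomy group of $h$ is $SO(4)$.

Finally, by \eqref{eq:delta} and \eqref{eq:infty},
$$|\Gamma|\geq\frac{|\Gamma|}{|\Gamma_1|}=\frac{D_d(a)D_{d+1}(a)}{a_1\,D_d(|z_1-x|\,a)^2}.$$
Since $d+1\leq n-1$, the right-hand side tends to infinity when $a_1\to0$ with the other weights fixed. Admissible weights are dense, so $|\Gamma|$ takes infinitely many values.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bach}]
Take $d=1$ and $n=b+1$. Let $g=\tau^{-2}h$, with $\tau$ as in the proof of Proposition \ref{prop:types}. The function $\tau$ is smooth and positive in every chart $\tilde O_j$. Near infinity, $|r|^2\tau=\frac12\sum a_i|1-z_i/\zeta|$ is smooth and positive. By \eqref{eq:infty}, $g$ extends to a smooth orbifold metric on $X\cup\{\infty\}$. It is Bach-flat because it is conformally Einstein.

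Two conformal K\"ahler metrics with the same complex structure are homothetic, so $g$ is a constant multiple of $\lambda^{2/3}h$. Hence $g$ is K\"ahler on the simply connected regular part of $X$. Its K\"ahler form is parallel, and so extends across the remaining finitely many points.

The scalar curvature satisfies $|s_g|=2\sqrt6\,|W^+|_g$, which is a positive constant times $1/\tau$. Evaluating $s_g=-6\tau^3\Delta_h(1/\tau)$ at a maximum of $1/\tau$ shows that the sign is positive. So $s_g>0$ on $X$ and $s_g(\infty)=0$.
\end{proof}

We end with two examples that can be checked by hand.

\begin{example}[Type II]
Let $n=3$, $d=1$, $(z_i)=(-1,0,1)$ and $a=(1,1,3)$. The pairs $(A_j,B_j/2)$ are
$$(-5,8),\quad(-3,-5),\quad(-1,-7),\quad(5,8).$$
They are primitive and generate $\Z^2$. The resulting Ricci-flat ALE orbifold is Hermitian non-K\"ahler for both orientations. Its three singular points have orders $49$, $16$ and $27$, and $|\Gamma|=80$.
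\end{example}

\begin{example}[Type III]
Let $n=5$, $d=2$, $(z_i)=(0,1,2,3,4)$ and $a=(1,1,2,1,3)$. We find:
\begin{center}
\begin{tabular}{c rrrrrr}
\toprule
$j$&$0$&$1$&$2$&$3$&$4$&$5$\\
\midrule
$A_j/4$&$32$&$-1$&$-17$&$-25$&$-19$&$32$\\
$B_j/8$&$-359$&$270$&$234$&$-216$&$-328$&$359$\\
$|\Gamma_j|$&&$91^2$&$66^2$&$2\cdot69^2$&$64^2$&$3\cdot35^2$\\
\bottomrule
\end{tabular}
\end{center}
The pairs $(A_j/4,B_j/8)$ are primitive and generate $\Z^2$. This orbifold has $b^+=b^-=2$ and $|\Gamma|=22976$, and it is of Type III for both orientations.
\end{example}

\begin{remark}
For $1\leq d\leq n-2$, the group $\Gamma$ is never conjugate in $O(4)$ to a subgroup of $SU(2)$. This agrees with the theorems of \cite{Na,Li,ADN1} on manifolds. Indeed, $\Gamma$ acts trivially on $\Lambda^+$ or on $\Lambda^-$ at infinity exactly when one of the linear functions $v_j\mapsto A_j/A_n$ and $v_j\mapsto B_j/B_n$ is integral on $\Lambda$. For $0<j<n$, terms of both signs occur in the sums \eqref{eq:D} defining $A_j$ and $B_j$. So $|A_j|<A_n$ and $|B_j|<B_n$. An integral one of these two functions would then vanish on $v_1$ and $v_2$, which are linearly independent.
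\end{remark}

\end{document}
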